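\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\I}{\mathbb I}
\newcommand{\Iw}{\mathbb I_\circ}
\newcommand{\Ib}{\mathbb I_\bullet}
\newcommand{\wb}{w_\bullet}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\bU}{\mathbf U}
\newcommand{\tU}{\widetilde{\mathbf U}}
\newcommand{\tUi}{\widetilde{\mathbf U}^\imath}
\newcommand{\tk}{\widetilde k}
\newcommand{\bL}{\mathbf L}
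\newcommand{\hL}{\widehat{\mathbf L}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\tH}{\widetilde{\mathcal H}}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\iLa}{\Lambda^\imath}
\newcommand{\oLa}{\overline\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{\mathsf t}
\newcommand{\dimv}{\operatorname{\underline{dim}}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Hall algebras for arbitrary Satake diagrams]{Hall algebras and quantum symmetric pairs of arbitrary Satake type}
\author{Claude}
\date{Autonomous unpublished manuscript}

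\subjclass[2020]{Primary 17B37, 16G20, 16T05.}
\keywords{Hall algebras, Quantum symmetric pairs, Satake diagrams, Reflection equation}

\begin{abstract}
We attach an $\imath$quiver algebra and an $\imath$Hall algebra to every Satake diagram of symmetrizable Kac-Moody type, with black vertices allowed, and we construct a Hall basis. The universal $\imath$quantum group of the diagram embeds in this $\imath$Hall algebra, and the embedding is an isomorphism in finite type. Hall algebra realizations were previously available only for quasi-split diagrams.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

The quantum symmetric pairs of Letzter \cite{Let99} and Kolb \cite{Ko14} are indexed by Satake diagrams $(\I=\Iw\sqcup\Ib,\tau)$. Such a diagram has white and black vertices and an involution, and it is called quasi-split if no vertex is black. Lu and Wang \cite{LW22} introduced a universal form $\tUi$ of the coideal subalgebra, and realized it as a Hall algebra for Dynkin quivers with involution. Their construction has two steps. One first adds a square-zero differential to a quiver $Q$, which gives the $\imath$quiver algebra $\iLa$. One then imposes relations on the Ringel-Hall algebra of $\iLa$ that replace a module by its cohomology times an element of a torus. This extends the work of Ringel, Green and Bridgeland \cite{Rin90,Gr95,Br13}, and it rests on the semi-derived Hall algebras of \cite{Gor13,LP21}. The realization was carried over to Kac-Moody type in \cite{LW23,LSh24}.

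All these results concern quasi-split diagrams, and so does the recent algebraic model by $\imath$Hopf algebras; see \cite{CLPRW}. To extend $\imath$Hall algebras to diagrams with black vertices is one of the open problems in Wang's ICM report \cite{W22}. Even in finite type the missing cases include $(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})$, $(E_6,F_4)$, and most of the pairs $(\mathfrak{so}_{m+n},\mathfrak{so}_m\oplus\mathfrak{so}_n)$ and $(\mathfrak{gl}_{m+n},\mathfrak{gl}_m\oplus\mathfrak{gl}_n)$.

Black vertices cause two difficulties. Let $\wb$ be the longest element of their Weyl group. First, the role of $\tau$ passes to $\wb\tau$. For $(\mathfrak{sl}_4,\mathfrak{sp}_4)$ this involution preserves the Euler form of no orientation, so it is not induced by a derived autoequivalence. Secondly, the torus elements in the Serre relations of $\tUi$ are replaced by noninvertible elements of the black quantum group.

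\subsection{}

In this paper we solve the problem for all Satake diagrams of symmetrizable Kac-Moody type. Let $Q$ be a valued quiver for the diagram over $\mathbb F_q$. We define $\iLa$ by placing a differential \emph{on the white vertices only}. No relation links the differential to an arrow with a black end.

The kernel and the image of such a differential are not submodules. In place of the cohomology of a module we therefore construct a linear combination of representations of $Q$. Its coefficients lie in the algebra $\bL$ generated by a torus and the black quantum group $\tU_\bullet$. The latter has finite type, and it is the algebra that Bridgeland's construction attaches to the black subquiver $Q_\bullet$. The \emph{$\imath$Hall algebra} $\tH(Q,\Ib,\tau)$ is obtained from the Ringel-Hall algebra of $\iLa$ by adjoining $\bL$ and identifying each module with this combination; see Definition~\ref{def:iHall}. For the $\imath$quivers of Lu and Wang we recover their construction (Proposition~\ref{prop:LW}).

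Write $u_i$ for the characteristic function of the simple module at $i$. Let $E_N$ denote the Hall basis of the positive half of $\tU_\bullet$, and let $\mathbf T$ be the group of torus monomials in $\bL$. We take $\tUi$ at the quantum parameter $q^{-1/2}$, with the notation of \S\ref{subsec:iQG}.

\begin{mainthm}[Theorems \ref{thm:basis} and \ref{thm:main}]
Let $(\Iw\sqcup\Ib,\tau)$ be any Satake diagram of symmetrizable Kac-Moody type.
\begin{enumerate}
\item The algebra $\tH(Q,\Ib,\tau)$ has the basis $\{[M]\,E_N\,k\}$, where $M$ and $N$ run over the isomorphism classes of representations of $Q$ and $Q_\bullet$, and $k\in\mathbf T$.
\item There are nonzero constants $z_i$ and an injective algebra homomorphism $\Psi:\tUi\to\tH(Q,\Ib,\tau)$ which is the identity on $\tU_\bullet$ and satisfies
\[
B_i\mapsto u_i\quad(i\in\I),\qquad\qquad \tk_i\mapsto z_i\tk_i\quad(i\in\Iw).
\]
\item In finite type, $\Psi$ is an isomorphism.
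\end{enumerate}
\end{mainthm}

We do not require $c_{i,\tau i}$ to be even, as was necessary in \cite{LW23,LSh24}. An edge reversed by $\tau$ is handled by the Fourier transform, a device from \cite{Lus93,SV99}.

\subsection{}

The heart of the matter is part (1). It says that counting extensions of $\iLa$-modules is compatible with passing to cohomology, so that the relations cause no collapse. The singularity category, which gives this in \cite{LW23}, plays no role here. We fix the white vector spaces of a representation and let the rest vary. A refinement of Green's formula, combined with the theorem of Radford and Majid \cite{Ra85,Ma94}, turns the resulting function spaces into finite-dimensional $\tU_\bullet$-modules. The differential identifies two subquotients of the white part, and we contract the two corresponding modules against each other. The contraction uses the $R$-matrix and the half twist of $\tU_\bullet$. Its shape is suggested by Noumi's formula $S=TG\overline T^{\,t}$ \cite{No96}, and it is the only place where quantum group theory enters the relations. The long exact cohomology sequence then reduces part (1) to the equality of two braids on nine strands.

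For part (2) we compute multiplication by a simple module and recognize it as a leading term of the action of $B_i$ on a parabolic Verma module. The idea of describing $\tUi$ by such leading terms is due to Kolb and Yakimov \cite{KY20,KY21}. No Serre relation has to be checked in the Hall algebra. In particular the $v$-binomial identities of \cite{LW23} are not needed.

\subsection{}

For $(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})$ the same idea gives a second realization, with no input from quantum groups. Consider flags of length $2n$ with an exact differential that preserves only the even steps. We show that the Hall algebra of this exact category, with no relations imposed, is a block triangular reflection equation algebra (Theorem~\ref{thm:AII}). Noumi's form of the $\imath$quantum group is a localized central reduction of it.

\subsection{}

Section~\ref{sec:QG} fixes our conventions for $\imath$quantum groups and proves two lemmas on braidings. In Section~\ref{sec:quiver} we define $\iLa$ and study Hall algebras relative to the white vertices. The $\imath$Hall algebra and its basis are constructed in Section~\ref{sec:Hall}, and the embedding $\Psi$ in Section~\ref{sec:main}. Section~\ref{sec:AII} treats type AII and can be read on its own.

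\section{Quantum symmetric pairs and braidings}\label{sec:QG}

In this section, we recall the universal $\imath$quantum groups and collect what we need about modules over their Levi subalgebras. Throughout, $\kk=\mathbb F_q$ and $v=\sqrt q$. Quantum groups and Hall algebras are defined over $\CC$.

\subsection{Quantum groups}

Let $C=(c_{ij})_{i,j\in\I}$ be a symmetrizable generalized Cartan matrix. A \emph{Satake diagram} \cite[Definition 2.3]{Ko14} consists of a partition $\I=\Iw\sqcup\Ib$, with $\Ib$ of finite type, and an involution $\tau$ of $\I$ preserving $C$ and $\Ib$. One requires that $\wb\alpha_j=-\alpha_{\tau j}$ for $j\in\Ib$, and that $\alpha_i(\rho_\bullet^\vee)\in\Z$ for $i=\tau i\in\Iw$.

Choose positive integers $d_i=d_{\tau i}$ such that $(\alpha_i,\alpha_j)=d_ic_{ij}$ is symmetric, and put $v_i=v^{d_i}$. For $\mu,\nu\in\Z\I$ set $\mu\cdot\nu=\sum_id_i\mu_i\nu_i$. We write $\nu=\nu_\circ+\nu_\bullet$ for the white and black parts of $\nu$. Let $\nu^\perp$ be the element of $\nu+\mathbb Q\Ib$ orthogonal to $\Ib$; it depends only on $\nu_\circ$.

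The algebra $\tU$ is generated by $E_i,F_i$ and commuting invertible elements $K_i,K_i'$ $(i\in\I)$. The relations are the quantum Serre relations and
\begin{gather*}
K_iE_jK_i^{-1}=(K_i')^{-1}E_jK_i'=v^{(\alpha_i,\alpha_j)}E_j,\qquad
K_iF_jK_i^{-1}=(K_i')^{-1}F_jK_i'=v^{-(\alpha_i,\alpha_j)}F_j,\\
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i'}{v_i-v_i^{-1}}.
\end{gather*}
It has a triangular decomposition $\bU^-\otimes\tU^0\otimes\bU^+$. We grade $\bU^-$ by $|F_i|=\alpha_i$. In terms of Lusztig's skew derivations we have \cite[3.1.6]{Lus93}
\begin{equation}\label{eq:comm}
[E_i,x]=\frac{K_i\;{}_ir(x)-r_i(x)K_i'}{v_i-v_i^{-1}}\qquad(x\in\bU^-).
\end{equation}

Let $\tU_\bullet$ and $\bU_\bullet^\pm$ be the subalgebras attached to $\Ib$. Put $\tk_i=K_iK'_{\tau i}$ for $i\in\Iw$. Let $\mathbf T$ be the free abelian group on these $\tk_i$ and on $K_j,K_j'$ $(j\in\Ib)$. We shall use the subalgebras
\[
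\bL^+=\bU_\bullet^+\,\CC[\mathbf T]\ \subseteq\ \bL=\bU^-_\bullet\,\bL^+\ \subseteq\ \hL=\tU_\bullet\,\tU^0 .
\]

\subsection{The $\imath$quantum groups}\label{subsec:iQG}

The universal $\imath$quantum group \cite{LW22,WZ23} is generated by $\bL$ and the elements $F_i+T_{\wb}(E_{\tau i})K_i'$ for $i\in\Iw$. We take it at the parameter $v^{-1}$. To keep a single parameter in our formulas, we transport it to $\tU$ by the isomorphism $\tU_{v^{-1}}\cong\tU_v$ which fixes $E_i,F_i$ and exchanges $K_i,K_i'$. Thus $\tUi\subseteq\tU$ is generated by $\bL$ and
\[
B_i=F_i+\mathcal E_iK_i\qquad(i\in\Iw),
\]
where $\mathcal E_i$ is the image of $T_{\wb}(E_{\tau i})$. As usual, $B_j=F_j$ for $j\in\Ib$.

We need $\mathcal E_i$ only up to a scalar. Consider the simple $\tU_\bullet$-module whose highest weight is the restriction of $-\alpha_i$. A reduced word for $\wb$ gives a monomial $E_{j_1}\cdots E_{j_m}$ that carries a lowest weight vector to a highest weight vector. For $x\in\bU^+$ of weight $\xi$, put $D_j(x)=E_jx-v^{-(\alpha_j,\xi)}xE_j$. By \cite[Lemma 3.5]{Ko14},
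\begin{equation}\label{eq:Ei}
\mathcal E_i\in\CC^\times\cdot D_{j_1}\cdots D_{j_m}(E_{\tau i}).
\end{equation}

Choose a set $\mathcal J$ of words $\mathbf j$ in $\I$ such that the monomials $F_{\mathbf j}$ form a basis of $\bU^-$. We use the following half of the PBW theorem.

\begin{proposition}[{\cite[Proposition 6.2]{Ko14}; cf. \cite[\S2]{WZ23}}]\label{prop:PBW}
We have $\tUi=\sum_{\mathbf j\in\mathcal J}B_{\mathbf j}\,\bL^+$.
\end{proposition}

This is usually stated for generic $v$. It amounts to saying that each Serre polynomial in $B_i,B_j$ is a combination of shorter monomials with coefficients in $\bL^+$. These relations are written out in \cite{KY21}; in the universal version the parameters are absorbed in the $\tk_i$. Their coefficients have poles only at $0$ and at roots of unity, so they hold at our value of $v$.

\subsection{Braidings}

We give $\hL$ the coproduct in which $\tU^0$ is spanned by grouplike monomials and
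\[
\Delta(E_j)=1\otimes E_j+E_j\otimes K_j,\qquad \Delta(F_j)=F_j\otimes1+K_j'\otimes F_j .
\]
Then $\bL$ is a Hopf subalgebra. Let $\cB$ be the category of locally finite $\Z\I$-graded $\hL$-modules on which $F_j$ and $E_j$ have degrees $\alpha_j$ and $-\alpha_j$, and on which
\[
K'_\mu\, y=K_\mu^{-1}y=v^{(\mu,|y|)}y.
\]
Morphisms preserve degrees. An object has \emph{white degree} $\beta$ if its degrees lie in $\beta+\Z\Ib$. For $\gamma\in\Z\I$ orthogonal to $\Ib$, let $\CC_\gamma$ be the one-dimensional object of degree $\gamma$.

Let $\Theta=1+\sum_{j\in\Ib}(v_j-v_j^{-1})E_j\otimes F_j+\cdots$ be the quasi-$R$-matrix of $\tU_\bullet$. Suppose that $Y,Z$ are $\hL$-modules and that one of them lies in $\cB$. Put $\Pi(y\otimes z)=y\otimes K'_{|y|}z$ if $Y\in\cB$, and $\Pi(y\otimes z)=K_{|z|}^{-1}y\otimes z$ if $Z\in\cB$. The maps
\[
\mathsf R_{Y,Z}=\Pi\,\Theta,\qquad c_{Y,Z}=\mathrm{flip}\circ\mathsf R_{Y,Z}:Y\otimes Z\longrightarrow Z\otimes Y
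\]
have the usual properties \cite[Chapters 4 and 32]{Lus93}. That is, the $c_{Y,Z}$ are natural isomorphisms of $\hL$-modules, and they satisfy the hexagon identities and hence the Yang-Baxter equation.

\begin{lemma}\label{lem:order}
Let $Y_1,\dots,Y_n$ be $\hL$-modules, all but at most one in $\cB$. Consider composites of the maps $c_{Y_s,Y_t}^{\pm1}$ with $s<t$, applied to adjacent tensor factors. Such a composite depends only on the initial and final arrangements of the factors.
\end{lemma}

\begin{proof}
For each arrangement and each pair of adjacent positions, exactly one of these maps is available. It suffices to check the Coxeter relations of the symmetric group. The quadratic and commuting relations are clear. The six arrangements of three adjacent factors form a hexagon. Read from the vertex $Y_r\otimes Y_s\otimes Y_t$ with $r<s<t$, its commutativity is the Yang-Baxter equation.
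\end{proof}

\subsection{The half twist}

Rescaling Lusztig's symmetry $T_{\wb}$ on weight spaces by rational powers of $v$ gives the \emph{half twist} $\tw$. It is a natural linear automorphism of the objects of $\cB$, and it carries degree $\nu$ to degree $\wb\nu$. By \cite{KR90,LS90}, in the form given in \cite{KT09,ST09},
\begin{equation}\label{eq:twist}
\tw E_j=-F_{\tau j}\tw,\quad \tw F_j=-E_{\tau j}\tw,\quad \tw K_j=K_{\tau j}^{-1}\tw,\qquad
\tw_{Y\otimes Z}=(\tw\otimes\tw)\,\mathsf R^\bullet_{Y,Z}.
\end{equation}
Here $\mathsf R^\bullet$ is the standard $R$-matrix of the semisimple quantum group of type $\Ib$. If $Y,Z$ have white degrees $\beta_1,\beta_2$, then $\mathsf R^\bullet_{Y,Z}=v^{-(\beta_1^\perp,\beta_2^\perp)}\mathsf R_{Y,Z}$.

Let $A,B\in\cB$ have white degrees $\tau\beta$ and $\beta$. A bilinear form $p:A\times B\to\CC$ is \emph{contravariant} if it pairs degree $\nu$ only with degree $\tau\nu$, and
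\[
p(F_ja,b)=p(a,K'_{\tau j}E_{\tau j}b),\qquad p(K_j'E_ja,b)=p(a,F_{\tau j}b)\qquad(j\in\Ib).
\]
If $p_1,p_2$ are contravariant, so is the form $p_1\otimes p_2$ on $(A_1\otimes A_2)\times(B_1\otimes B_2)$. Put
\[
\widehat p\,(a\otimes b)=v^{-(\beta^\perp,\tau\beta^\perp)/2}\,p(a,\tw b),\qquad
\gamma(\beta)=\beta+\tau\wb\beta=\beta^\perp+\tau\beta^\perp .
\]

\begin{lemma}\label{lem:hat}
The map $\widehat p:A\otimes B\to\CC_{\gamma(\beta)}$ is a morphism in $\cB$, and $\bL$ acts on its target by the counit. Moreover,
\[
\widehat{p_1\otimes p_2}=(\widehat p_1\otimes\widehat p_2)\circ(1\otimes c^{-1}_{B_1,A_2}\otimes1).
\]
\end{lemma}

\begin{proof}
If $\widehat p\,(a\otimes b)\ne0$, then $|a|=\tau\wb|b|$. Since $\tau\wb=-1$ on $\Z\Ib$, this gives $|a|+|b|=\gamma(\beta)$. This vector is fixed by $\tau$ and orthogonal to $\Ib$, so $\bL$ acts trivially on $\CC_{\gamma(\beta)}$. By \eqref{eq:twist},
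\begin{align*}
\widehat p\,(F_ja\otimes b)&=-\widehat p\,(a\otimes K_jF_jb)=-\widehat p\,(K_j'a\otimes F_jb),\\
\widehat p\,(E_ja\otimes K_jb)&=\widehat p\,(K_j'E_ja\otimes b)=-\widehat p\,(a\otimes E_jb).
\end{align*}
Hence $\widehat p$ is a morphism.

For the last formula, we let each operator act on the factors named by its subscripts. By \eqref{eq:twist},
\[
\widehat{p_1\otimes p_2}=v^{-(\beta_1^\perp,\tau\beta_2^\perp)-(\beta_1^\perp,\beta_2^\perp)}\,\widehat p_1\,\widehat p_2\,\mathsf R_{B_1,B_2}
=v^{-(\beta_1,\gamma(\beta_2))}\,\widehat p_1\,\widehat p_2\,\mathsf R_{B_1,B_2}.
\]
Naturality of $c_{B_1,-}$ with respect to $\widehat p_2$ gives $\widehat p_2\,\mathsf R_{B_1,B_2}\mathsf R_{B_1,A_2}=v^{(\beta_1,\gamma(\beta_2))}\widehat p_2$. So the right side above equals $\widehat p_1\widehat p_2\,\mathsf R_{B_1,A_2}^{-1}$, as required.
\end{proof}

\section{$\imath$Quiver algebras and relative Hall algebras}\label{sec:quiver}

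In this section, we define the $\imath$quiver algebra of a Satake diagram. We then refine the bialgebra structure of a Ringel-Hall algebra by keeping the white vector spaces fixed.

\subsection{The $\imath$quiver algebras}

Let $Q$ be a quiver on $\I$ without loops, with $-(\alpha_i,\alpha_j)/\operatorname{lcm}(d_i,d_j)$ arrows between distinct vertices $i$ and $j$. For each pair $\{i,\tau i\}$ with $c_{i,\tau i}$ odd, we single out one arrow joining $i$ and $\tau i$ and call it \emph{odd}. We orient the other arrows so that $\tau$ extends to an involution $a\mapsto\tau a$ of them which preserves the orientation. This is always possible, since we allow oriented cycles.

Put $\kk_i=\mathbb F_{q^{d_i}}$. A \emph{graded space} $V$ is a family of finite-dimensional $\kk_i$-spaces $V_i$, and subspaces are always graded. We write $V=V_\circ\oplus V_\bullet$, and call $V$ \emph{white} if $V_\bullet=0$. Let $\GL_\nu$ be the automorphism group of a graded space of dimension vector $\nu$. Set
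\[
\mathsf E(V,V')=\bigoplus_{a:i\to j}\Hom_{\kk_i\cap\kk_j}(V_i,V'_j),\qquad
\langle\mu,\nu\rangle=\mu\cdot\nu-\dim_\kk\mathsf E(V,V'),
\]
where $\mu=\dimv V$ and $\nu=\dimv V'$. Then $\langle\mu,\nu\rangle+\langle\nu,\mu\rangle=(\mu,\nu)$. A representation of $Q$ is a pair $(V,x)$ with $x\in\mathsf E(V,V)$. These are the finite-dimensional modules over a hereditary algebra $\kk Q$, which is the path algebra when all $d_i$ equal $1$.

\begin{definition}
The \emph{$\imath$quiver algebra} $\iLa$ is obtained from $\kk Q$ by adding a $\kk_i$-linear arrow $\eps_i:i\to\tau i$ for each \emph{white} vertex $i$, with the relations
\begin{align}
\eps_{\tau i}\eps_i&=0&&(i\in\Iw),\label{eq:rel1}\\
\eps_j\,a&=\tau(a)\,\eps_i&&(a:i\to j\text{ not odd},\ i,j\in\Iw).\label{eq:rel2}
\end{align}
We write $\oLa$ for the algebra in which only \eqref{eq:rel1} is imposed.
\end{definition}

Let $\Lambda$ be one of $\kk Q$, $\iLa$, $\oLa$. Its twisted Ringel-Hall algebra $\cH(\Lambda)$ consists of the finitely supported functions on the isomorphism classes of finite-dimensional modules, with
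\[
(fg)(M)=\sum_{N\subseteq M}v^{\langle\dimv M/N,\,\dimv N\rangle}f(M/N)\,g(N).
\]
We put $[M]=|\Aut M|\,1_M$, which matches the conventions of \cite{Br13,LW23}. Let $u_i=1_{S_i}$, where $S_i$ is the simple module of dimension vector $\alpha_i$.

\begin{theorem}[\cite{Rin90,Gr95}; see also \cite{SV01,DX02}]\label{thm:RG}
The assignment $F_i\mapsto u_i$ defines an embedding $\bU^-\to\cH(\kk Q)$, which takes Lusztig's twisted coproduct to Green's. It is bijective in finite type.
\end{theorem}

We identify $\bU^-$ with its image. In particular $\bU^-_\bullet=\cH(\kk Q_\bullet)$. For a representation $N$ of $Q_\bullet$, let $E_N\in\bU_\bullet^+$ be the image of $[N]$ under $F_j\mapsto E_j$.

\subsection{A relative Green formula}

Let $W$ be a white space. Consider the representations $(V,x)$ of $Q$ with $V_\circ=W$, up to isomorphisms which are the identity on $W$. Let $\HH(W)$ be the space of finitely supported functions on these classes. It is graded by dimension vectors and is functorial for isomorphisms of $W$. Note that $\HH(0)=\bU_\bullet^-$.

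For a subspace $W'\subseteq W$, we define maps
\[
\Ind_{W'}:\HH(W/W')\otimes\HH(W')\longrightarrow\HH(W),\qquad
\Res_{W'}:\HH(W)\longrightarrow\HH(W/W')\otimes\HH(W').
\]
In bidegree $(\mu,\nu)$ they are given by
\begin{align*}
\Ind_{W'}(f\otimes g)(M)&=v^{\langle\mu,\nu\rangle}\sum_{N\subseteq M,\ N_\circ=W'}f(M/N)\,g(N),\\
(\Res_{W'}h)(x'',x')&=v^{-\langle\mu,\nu\rangle}\,\frac1{|\mathsf E(V'',V')|}\sum_{z\in\mathsf E(V'',V')}h(x_z).
\end{align*}
In the second formula $(V'',x'')$ and $(V',x')$ have white parts $W/W'$ and $W'$. We identify $W$ with $W/W'\oplus W'$, and $x_z$ is the block triangular structure on $V''\oplus V'$ with entries $x'',x',z$. Another splitting of $W$ only translates $z$. As in the absolute case, $\Ind$ is associative and $\Res$ is coassociative. We omit subscripts when they are clear.

Given two subspaces $W',U\subseteq W$, put
\[
W_{(1)}=W/(W'+U),\quad W_{(2)}=U/(W'\cap U),\quad W_{(3)}=W'/(W'\cap U),\quad W_{(4)}=W'\cap U,
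\]
and $n(W',U)=\dimv W_{(2)}\cdot\dimv W_{(3)}$.

\begin{lemma}\label{lem:Green}
Let $f\in\HH(W/W')$ and $g\in\HH(W')$. Write $\Res f=\sum f_1\otimes f_2$ and $\Res g=\sum g_3\otimes g_4$, where the factor with index $s$ is homogeneous and lies in $\HH(W_{(s)})$. Then
\[
\Res_U\Ind_{W'}(f\otimes g)=q^{-n(W',U)}\sum v^{(|f_2|,|g_3|)}\Ind(f_1\otimes g_3)\otimes\Ind(f_2\otimes g_4).
\]
\end{lemma}

\begin{proof}
Evaluate the left side at $(x'',x')$, and ignore the powers of $v$ at first. We get a sum over the subspaces $N\subseteq V=V''\oplus V'$ with $N_\circ=W'$. The summand is the average over $z$ of $f(V/N)g(N)$, counted when $N$ is stable under $x_z$.

The subspaces $N$ and $V'$ cut $V$ into four pieces $V_{(s)}$ as above, of dimension vectors $\nu_s$. A nonzero summand requires $V_{(3)}\subseteq V''$ and $V_{(4)}\subseteq V'$ to be subrepresentations. Given these two, there are $q^{\nu_3\cdot\nu_2-n(W',U)}$ choices of $N$. Fix one, and split $V$ compatibly with $N$ and $V'$. Then $N$ is stable exactly when the block of $z$ in $\mathsf E(V_{(3)},V_{(2)})$ vanishes. The blocks in $\mathsf E(V_{(1)},V_{(2)})$ and $\mathsf E(V_{(3)},V_{(4)})$ are free, and averaging over them gives the restrictions of $f$ and $g$.

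We thus obtain the terms of the right side, with the factor $q^{\langle\nu_3,\nu_2\rangle-n(W',U)}$. The powers of $v$ agree because
\begin{align*}
&\langle\nu_1+\nu_2,\nu_3+\nu_4\rangle-\langle\nu_1+\nu_3,\nu_2+\nu_4\rangle+2\langle\nu_3,\nu_2\rangle\\
&\qquad=(\nu_2,\nu_3)+\langle\nu_1,\nu_3\rangle+\langle\nu_2,\nu_4\rangle-\langle\nu_1,\nu_2\rangle-\langle\nu_3,\nu_4\rangle.\qedhere
\end{align*}
\end{proof}

\subsection{A relative pairing}

A \emph{$\tau$-isomorphism} $\theta:A\to B$ of graded spaces is a family of isomorphisms $A_i\to B_{\tau i}$. Suppose that $A$ and $B$ are white. We define a pairing $p_\theta:\HH(A)\times\HH(B)\to\CC$ which pairs degree $\nu$ only with degree $\tau\nu$.

Fix a nontrivial character $\psi:\kk\to\CC^\times$. Extend $\theta$ to a $\tau$-isomorphism $V\to\widetilde V$, where $V_\circ=A$, $\widetilde V_\circ=B$ and $\dimv V=\nu$. Set
\[
p_\theta(f,g)=\frac{v^{\dim_\kk V_\bullet}}{|\GL_{\nu_\bullet}|}\sum_{x\in\mathsf E(V,V)}\ \sum_{y\in\mathsf E(\widetilde V,\widetilde V)}f(x)\,g(y)\prod_a\mathcal K_a(x,y).
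\]
If $a$ is not odd, $\mathcal K_a$ is $1$ when $\theta x_a=y_{\tau a}\theta$, and $0$ otherwise. For an odd arrow $a:i\to\tau i$,
\[
\mathcal K_a(x,y)=|\Hom_{\kk_i}(V_i,V_{\tau i})|^{-1/2}\,\psi\big(\Tr_\kk(\theta^{-1}y_a\theta x_a)\big).
\]
Without odd arrows, $p_\theta$ counts the isomorphisms that extend $\theta$. In all cases $p_\theta(f,g)=p_{\theta^{-1}}(g,f)$, and $p(u_j,u_{\tau j})=(v_j-v_j^{-1})^{-1}$ for $j\in\Ib$.

\begin{lemma}\label{lem:pair}
Let $A'\subseteq A$, and let $\theta'',\theta'$ be the maps induced by $\theta$ on $A/A'$ and $A'$. Then
\[
p_\theta\big(\Ind_{A'}(f''\otimes f'),g\big)=q^{\dimv A/A'\,\cdot\,\dimv A'}\,(p_{\theta''}\otimes p_{\theta'})\big(f''\otimes f',\Res_{\theta A'}g\big).
\]
\end{lemma}

\begin{proof}
Let $\mu,\nu$ be the degrees of $f'',f'$. The subspaces $N\subseteq V$ with $N_\circ=A'$ and $\dimv N=\nu$ are conjugate under the black group. So we may fix one of them and replace $|\GL_{(\mu+\nu)_\bullet}|$ by $|\GL_{\mu_\bullet}||\GL_{\nu_\bullet}|\,q^{\mu_\bullet\cdot\nu_\bullet}$. The vertices then contribute $v^{\mu\cdot\nu}q^{-\mu_\bullet\cdot\nu_\bullet}=q^{\mu_\circ\cdot\nu_\circ}v^{-\mu\cdot\nu}$ to the left side, as they do to the right side.

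Now fix an arrow $a$, and let $n$ be the dimension of the space of off-diagonal blocks of $x_a$. This arrow contributes $v^{-n}$ to the twist in $\Ind$.

If $a$ is not odd, then $y_{\tau a}$ is determined by $x_a$. The sum over the off-diagonal block is $q^n$ times the average. The resulting factor $v^n$ is the contribution of $\tau a$ to the twist in $\Res$.

If $a$ is odd, the sum over the off-diagonal block of $x_a$ gives $q^n$ when $y_a$ preserves $\theta N$, and $0$ otherwise. The sum over the off-diagonal block of $y_a$, of dimension $n'$ say, is $q^{n'}$ times the average. The normalizations of the kernels differ by $v^{-n-n'}$. The total is $v^{n'}$, which is the contribution of $a$ to the twist in $\Res$.
\end{proof}

The same proof applies with $\tau$ replaced by the identity and no arrow declared odd. Conjugating the second argument then gives a positive definite Hermitian form on $\HH(W)$ which satisfies Lemma~\ref{lem:pair}.

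\subsection{Coinvariants}

For $h\in\HH(W)$ and $j\in\Ib$, let $r_j(h)\otimes u_j$ and $u_j\otimes{}_jr(h)$ be the indicated components of $\Res_0h$ and $\Res_Wh$. Put
\[
\VV(W)=\bigcap_{j\in\Ib}\Ker r_j\ \subseteq\ \HH(W).
\]
No nonzero element of positive degree in $\bU_\bullet^-$ is killed by all $r_j$. Hence $f\in\VV(W)$ if and only if $\Res_0f=f\otimes1$, and $\VV(0)=\CC$.

\begin{proposition}\label{prop:V}
\begin{enumerate}
\item Multiplication $\VV(W)\otimes\bU_\bullet^-\to\HH(W)$ is bijective. Let $\vartheta:\HH(W)\to\VV(W)$ be the projection with kernel $\sum_{j\in\Ib}\HH(W)u_j$.
\item The space $\VV(W)$ is a finite-dimensional object of $\cB$, with
\[
F_j\cdot f=u_jf-v^{(\alpha_j,|f|)}fu_j,\qquad E_j\cdot f=(v_j-v_j^{-1})^{-1}K_j\cdot{}_jr(f).
\]
\item The maps $\Ind$ and $\res:=(\vartheta\otimes1)\Res$ restrict to morphisms in $\cB$ between $\VV(W)$ and $\VV(W/W')\otimes\VV(W')$. The map $\res$ is coassociative, and
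\begin{equation}\label{eq:Mackey}
\res_U\Ind_{W'}=q^{-n(W',U)}(\Ind\otimes\Ind)\big(1\otimes c_{\VV(W_{(2)}),\VV(W_{(3)})}\otimes1\big)(\res\otimes\res).
\end{equation}
\item Let $f\in\VV(W)$ and $\Res_{W'}f=\sum f''\otimes f'$. In $\VV(W/W')\otimes\hL\otimes\VV(W')$ we have
\[
(1\otimes c_{\VV(W'),\hL})(\res_{W'}f\otimes1)=\sum f''K'_{|f'|}\otimes f' ,
\]
where $f''$ is regarded as an element of $\VV(W/W')\otimes\bU^-_\bullet$.
\item The form $p_\theta$ is contravariant on $\VV(A)\times\VV(B)$. On the spaces $\VV$, Lemma~\ref{lem:pair} holds with $\res$ in place of $\Res$.
\end{enumerate}
\end{proposition}

\begin{proof}
We assemble the spaces $\HH(W)$ into one Hopf algebra, as is done for Hopf monoids in \cite{AM10}. Take an alphabet with infinitely many letters of each color $i\in\Iw$. For a word $\mathbf w$, let $W_{\mathbf w}$ be the white space with one basis vector for each position. On $\bigoplus_{\mathbf w}\HH(W_{\mathbf w})$ define a product by concatenation and $\Ind$. Define a coproduct as the sum of $\Res_U$ over all coordinate subspaces $U$. By Lemma~\ref{lem:Green} this is a connected graded bialgebra, twisted by $\chi(\mu,\nu)=v^{(\mu,\nu)}q^{-\mu_\circ\cdot\nu_\circ}$.

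Adjoin grouplike elements $g_\mu$ with $g_\mu h=\chi(\mu,|h|)hg_\mu$, and put $\Delta h=\sum h''g_{|h'|}\otimes h'$. We get a Hopf algebra with a projection onto the Hopf subalgebra $\mathbf B$ of the empty word. We identify $\mathbf B$ with a Hopf subalgebra of $\hL$ by $u_j=F_j$ and $g_\mu=K'_\mu$. The right coinvariants are $\mathbf V=\bigoplus_{\mathbf w}\VV(W_{\mathbf w})$.

The theorem of Radford and Majid \cite{Ra85,Ma94} states the following. The whole Hopf algebra is $\mathbf V\otimes\mathbf B$. The space $\mathbf V$ is a Yetter-Drinfeld module over $\mathbf B$, for the adjoint action and the left coaction $f\mapsto\sum f_{(-1)}\otimes f_{(0)}$. It is a braided Hopf algebra with coproduct $\sum f^{(1)}\otimes f^{(2)}=(\vartheta\otimes1)\Delta f$, for the braiding $f\otimes g\mapsto\sum f_{(-1)}\cdot g\otimes f_{(0)}$. Finally,
\begin{equation}\label{eq:Radford}
\Delta f=\sum f^{(1)}(f^{(2)})_{(-1)}\otimes(f^{(2)})_{(0)}.
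\end{equation}
For a word without repeated letters, distinct coordinate subspaces give distinct graded components. Also, any two subspaces of a white space are coordinate subspaces for some basis. So each of these statements holds for individual subspaces. This proves (1).

The first formula in (2) is the adjoint action. The ${}_jr$ are components of the coaction, so they preserve $\VV(W)$ and satisfy the Serre relations. Hence so do the $E_j$. The relation for $[E_j,F_l]$ follows from
\[
{}_jr(F_l\cdot f)=\delta_{jl}\big(1-v^{2(\alpha_j,|f|)}\big)f+v^{(\alpha_j,\alpha_l)}F_l\cdot{}_jr(f).
\]

By Lemma~\ref{lem:pair}, $\sum_j\HH(A)u_j$ is orthogonal to $\VV(B)$, and the same holds with $A$ and $B$ exchanged. This proves the second assertion of (5). For $f\in\VV(A)$ and $g\in\VV(B)$ it also gives
\[
p_\theta(F_j\cdot f,g)=p_\theta(u_jf,g)=(v_j-v_j^{-1})^{-1}p_\theta\big(f,{}_{\tau j}r(g)\big)=p_\theta(f,K'_{\tau j}E_{\tau j}\cdot g).
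\]
The other contravariance identity follows by symmetry.

Likewise, $F_j$ is adjoint to $K_j'E_j$ for the Hermitian form. So $\VV(W)=\Ker E_j\oplus F_j\VV(W)$. By induction on the degree, $\VV(W)$ is spanned by vectors $F_j^mf$ with $E_jf=0$ and $K_jf=v_j^nf$ for some $n\in\Z$. For $f\neq0$, the square norm of $F_j^mf$ is a positive multiple of $\prod_{s=1}^m[s]_{v_j}[n-s+1]_{v_j}$. Positivity forces $n\ge0$ and $F_j^{n+1}f=0$. Hence $\VV(W)$ is integrable, and its set of degrees is stable under $\wb$. With $\beta=\dimv W$, the degrees lie in the finite set $(\beta+\N\Ib)\cap(\wb\beta-\N\Ib)$. This proves (2).

By the hexagon identity, $f\mapsto c_{\VV(W),\hL}(f\otimes1)$ is a coaction of $\mathbf B$. By the formula for $E_j$, it begins with
\[
K'_{|f|}\otimes f+\sum_jF_jK'_{|f|-\alpha_j}\otimes{}_jr(f),
\]
and so does the Yetter-Drinfeld coaction. The two agree by induction on the degree, because $\bU_\bullet^-$ has no primitive elements of height greater than one. Now (4) is \eqref{eq:Radford}. It also follows that the Yetter-Drinfeld braiding is $q^{-\mu_\circ\cdot\nu_\circ}c$ in bidegree $(\mu,\nu)$. So (3) expresses that $\mathbf V$ is a braided bialgebra.
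\end{proof}

For a $\tau$-isomorphism $\theta:A\to B$ of white spaces, we write
\[
e_\theta=\widehat{p_\theta}:\VV(A)\otimes\VV(B)\longrightarrow\CC .
\]

\section{The $\imath$Hall algebras}\label{sec:Hall}

In this section, we define the cohomology of a $\iLa$-module with coefficients in $\bL$. We prove that it is compatible with the Hall product, and deduce the Hall basis.

\subsection{The black double}

Let $\Lambda$ be one of $\kk Q$, $\iLa$, $\oLa$. Extension by zero gives inclusions of vector spaces $\cH(\kk Q)\subseteq\cH(\iLa)\subseteq\cH(\oLa)$. Restriction of functions gives algebra epimorphisms in the opposite direction, since each of these module categories is closed under subquotients in the next.

A \emph{white complex} is a white space $W$ with maps $\eps_i$ satisfying \eqref{eq:rel1}. An element $f\in\cH(\oLa)$ is a finitely supported family of elements $f(W)\in\HH(W)$, indexed by white complexes and compatible with their isomorphisms. In these terms,
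\begin{equation}\label{eq:prod}
(fg)(W)=\sum_{\text{subcomplexes }W'\subseteq W}\Ind_{W'}\big(f(W/W')\otimes g(W')\big).
\end{equation}

Let $R(\Lambda)$ consist of those $f\in\cH(\Lambda)$ with $f(W)\in\VV(W)$ for all $W$. We abbreviate $R=R(\kk Q)$. For $j\in\Ib$, the maps $r_j$, ${}_jr$ and multiplication by $u_j$ on either side do not affect $\eps$ or the arrows between white vertices. So Proposition~\ref{prop:V} shows that $R(\Lambda)$ is an algebra in $\cB$, and that $\cH(\Lambda)=R(\Lambda)\otimes\bU_\bullet^-$.

We define the \emph{black double} as the smash product
\[
\cD(\Lambda)=R(\Lambda)\rtimes\bL=\cH(\Lambda)\otimes\bL^+ .
\]
It contains $\cH(\Lambda)$ and $\bL$ as subalgebras, with $u_j=F_j$. The torus acts on $\cH(\Lambda)$ through the grading, and \eqref{eq:comm} holds for $i\in\Ib$ and $x\in\cH(\Lambda)$.

\subsection{The cohomology map}

Let $\theta:A\to B$ be a $\tau$-isomorphism of white spaces, let $Y\in\cB$, and let $X$ be any $\hL$-module. Define
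\begin{gather}
\lambda_\theta:\VV(A)\otimes Y\otimes\VV(B)\otimes X\longrightarrow Y\otimes X,\notag\\
\lambda_\theta=(1\otimes1\otimes e_\theta)\,\big(c^{-1}_{Y\otimes X,\VV(A)}\otimes1\big)\,\big(1\otimes1\otimes c_{\VV(B),X}\big).\label{eq:lambda}
\end{gather}
In words, $\VV(B)$ moves to the right behind $X$, then $\VV(A)$ moves to the right in front of $Y$ and $X$, and the two are contracted. By Lemma~\ref{lem:hat}, $\lambda_\theta$ is $\bL$-linear. It is natural in $Y$ and $X$.

Let $H$ be a white space and $\beta\in\N\Iw$. Choose a white complex $W$ for which $B=\im\eps$ has dimension vector $\beta$, together with an identification $Z/B=H$, where $Z=\Ker\eps$. These data are unique up to isomorphism. The differential induces a $\tau$-isomorphism $\theta:A=W/Z\to B$. Restriction along $B\subseteq Z\subseteq W$ is a map
\[
\res:\VV(W)\longrightarrow\VV(A)\otimes\VV(H)\otimes\VV(B).
\]
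We define $\kappa_X:R(\oLa)\otimes X\to R\otimes X$ by
\begin{equation}\label{eq:kappa}
\kappa_X(f\otimes x)(H)=\sum_{\beta\in\N\Iw}\frac1{|\GL_\beta|}\,\lambda_\theta\big(\res f(W)\otimes x\big).
\end{equation}

Take $X=\hL$ and $x=1$. The two braidings contribute $K_{\tau\beta}$, $K'_\beta$ and elements of $\tU_\bullet$. So the summand indexed by $\beta$ lies in $\VV(H)\otimes\tU_\bullet\,\tk_{\tau\beta}$. Hence $\kappa_{\hL}$ restricts to a map of $\bL$-bimodules
\[
\kappa:\cD(\oLa)\longrightarrow R\otimes\bL=\cH(\kk Q)\otimes\bL^+ .
\]
It is a projection onto this subspace of $\cD(\oLa)$. By naturality, if $\kappa(f)=\sum r\otimes l$, then $\kappa_X(f\otimes x)=\sum r\otimes lx$ for every $X$.

\begin{lemma}\label{lem:factor}
The map $\kappa$ factors through the restriction $\cD(\oLa)\to\cD(\iLa)$.
\end{lemma}

\begin{proof}
Consider the arrows that occur in \eqref{eq:rel2}. That relation says that they preserve $B$ and $Z$, and that $\theta$ intertwines the induced maps on $A$ and $B$. Suppose that $f\in R(\oLa)$ vanishes on $\iLa$-modules. Then $\Res f(W)$ vanishes wherever $\theta$ intertwines these arrows. This property is preserved by $\vartheta$ and by the action of $\hL$ on each tensor factor, hence by $c$ and $\tw$. The pairing $p_\theta$ only involves representations on which $\theta$ intertwines these arrows. So $\kappa(f)=0$.
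\end{proof}

\begin{definition}\label{def:iHall}
The \emph{$\imath$Hall algebra} $\tH(Q,\Ib,\tau)$ is the quotient of $\cD(\iLa)$ by the two-sided ideal generated by the elements $[M]-\kappa([M])$, for all $\iLa$-modules $M$.
\end{definition}

\begin{example}
For $i\in\Iw$, let $\mathbb K_i$ be the module of dimension vector $\alpha_i+\alpha_{\tau i}$ on which $\eps_i$ is nonzero and all other arrows vanish. Then $\res[\mathbb K_i]$ is a multiple of $u_i\otimes u_{\tau i}$. The vector $u_{\tau i}$ is killed by the black $E_j$, and $e_\theta$ pairs it only with degree $\wb\alpha_i$. So \eqref{eq:lambda} gives
\[
\kappa([\mathbb K_i])=Z_i\,\tk_i,\qquad Z_i\in\bU_\bullet^+\text{ of weight }\wb\alpha_i-\alpha_i .
\]
If $i$ has no black neighbor, then $Z_i$ is a scalar, as in \cite{LW22}. For $(\mathfrak{sl}_4,\mathfrak{sp}_4)$, with $\Ib=\{1,3\}$, the element $Z_2$ is a multiple of $E_1E_3$. This product is visible in the Serre relations of that pair \cite{Ko14}.
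\end{example}

\subsection{An $\imath$Hall multiplication formula}

Let $f,g\in R(\oLa)$. Fix a white space $H$, a subspace $H_2$ with quotient $H_1$, and $\boldsymbol\beta=(\beta_1,\beta_2,\beta_3)\in(\N\Iw)^3$. Choose $\tau$-isomorphisms $\theta_s:A_s\to B_s$ with $\dimv B_s=\beta_s$, and write $e_s=e_{\theta_s}$. Form the white complexes
\begin{equation}\label{eq:WW}
W''=A_1\oplus A_2\oplus H_1\oplus B_1,\qquad W'=A_3\oplus H_2\oplus B_2\oplus B_3,
\end{equation}
with differentials $\theta_1$ and $\theta_3$ respectively. We filter them so that the summands are listed from top to bottom.

In this subsection we abbreviate $\VV(A_1)$ to $A_1$, and so on, and we omit tensor signs. Let $X=\hL$. Restriction along the two filtrations gives an element
\[
\xi=\res f(W'')\otimes\res g(W')\otimes1\ \in\ A_1A_2H_1B_1\,A_3H_2B_2B_3\,X .
\]
Order the nine factors by
\begin{equation}\label{eq:order}
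B_1<B_2<B_3<H_1<H_2<X<A_3<A_2<A_1 .
\end{equation}
Lemma~\ref{lem:order} then provides a canonical isomorphism between any two arrangements of them. Let $\sigma$ be the one from the arrangement of $\xi$ to $H_1H_2X\,A_1B_1\,A_2B_2\,A_3B_3$. Put
\[
\Gamma_{H_2,\boldsymbol\beta}(f,g)=(\Ind_{H_2}\otimes1\otimes e_1\otimes e_2\otimes e_3)\,\sigma(\xi)\ \in\ \VV(H)\otimes X .
\]

\begin{proposition}\label{prop:mult}
For $f,g\in R(\oLa)$ we have
\begin{equation}\label{eq:mult}
\kappa(fg)(H)=\sum_{H_2\subseteq H}\ \sum_{\boldsymbol\beta}\frac{\Gamma_{H_2,\boldsymbol\beta}(f,g)}{|\GL_{\beta_1}||\GL_{\beta_2}||\GL_{\beta_3}|}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\beta$ and $W$ as in \eqref{eq:kappa}, and expand $(fg)(W)$ by \eqref{eq:prod}.

\emph{Counting subcomplexes.} A subcomplex $W'\subseteq W$ determines the image $H_2\subseteq H$ of $W'\cap Z$, and a flag
\[
B_3:=\eps W'\ \subseteq\ B_{23}:=W'\cap B\ \subseteq\ B .
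\]
Put $B_2=B_{23}/B_3$, $B_1=B/B_{23}$ and $\beta_s=\dimv B_s$. Let $A_1,A_2,A_3$ be the subquotients of $A$ that correspond to these under $\theta$, and put $A_{12}=A/A_3$.

The filtration $B\subseteq Z\subseteq W$ induces the pieces $A_3,H_2,B_{23}$ on $W'$, and the pieces $A_{12},H_1,B_1$ on $W/W'$. After refining $B_{23}$ and $A_{12}$, we see that $W'$ and $W/W'$ are the filtered complexes \eqref{eq:WW}. The isomorphism $\theta_2$ is induced by the connecting map in cohomology.

Conversely, given $H_2$ and the flag, any subspace of $W$ with pieces $A_3,H_2,B_{23}$ is a subcomplex. So the number of $W'$ with given $H_2$ and $\boldsymbol\beta$ is
\begin{equation}\label{eq:count}
\frac{|\GL_\beta|\;q^{\,n-m}}{|\GL_{\beta_1}||\GL_{\beta_2}||\GL_{\beta_3}|},
\end{equation}
where
\[
m=\sum_{s<t}\beta_s\cdot\beta_t,\qquad n=\beta_1\cdot(\dimv A_3+\dimv H_2)+\dimv H_1\cdot\dimv A_3 .
\]

\emph{The contribution of one subcomplex.} Apply \eqref{eq:Mackey} to $B\subseteq W$ and then to $H\subseteq W/B$. This shows that $\res\circ\Ind_{W'}$ is $q^{-n}$ times the following composite. First restrict to $A_{12}H_1B_1\,A_3H_2B_{23}$. Then apply $c_{B_1,A_3H_2}$ and $c_{H_1,A_3}$. Finally induce from $A_{12}A_3\,H_1H_2\,B_1B_{23}$ to $AHB$.

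By naturality, the three inductions commute with the braidings in $\lambda_\theta$. So we must evaluate $e_\theta\circ(\Ind\otimes\Ind)$ on $A_{12}A_3\,B_1B_{23}$. Since $B_3\subseteq B_{23}$, formula \eqref{eq:Mackey} gives $\res_{B_3}\Ind_{B_{23}}=(\Ind\otimes1)(1\otimes\res)$. Use Proposition~\ref{prop:V}(5) once in each argument of $p_\theta$. Since $\tw$ commutes with $\Ind$ and $\res$, we get
\[
e_\theta\circ(\Ind\otimes\Ind)=q^m\,\widehat{p}\circ(\res\otimes1\otimes1\otimes\res),\qquad p=p_{\theta_1}\otimes p_{\theta_2}\otimes p_{\theta_3}.
\]
By Lemma~\ref{lem:hat}, $\widehat p$ is $e_1\otimes e_2\otimes e_3$ preceded by $c^{-1}_{B_1,A_3}$, $c^{-1}_{B_2,A_3}$ and $c^{-1}_{B_1,A_2}$. By naturality again, the two new restrictions may be performed before all the braidings.

Every braiding we have used has the form $c_{Y,Y'}^{\pm1}$ with $Y<Y'$ in \eqref{eq:order}. So their composite is $\sigma$, and $W'$ contributes $q^{m-n}\,\Gamma_{H_2,\boldsymbol\beta}(f,g)/|\GL_\beta|$. Multiplying by \eqref{eq:count} gives \eqref{eq:mult}.
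\end{proof}

\begin{proposition}\label{prop:ideal}
For all $x,y\in\cD(\oLa)$ we have $\kappa(xy)=\kappa\big(\kappa(x)\kappa(y)\big)$.
\end{proposition}

\begin{proof}
Suppose first that $x=f$ and $y=g$ lie in $R(\oLa)$. By the definition of a smash product, $\kappa(f)\kappa(g)$ is obtained from
\[
\kappa_{R\otimes X}\big(f\otimes\kappa_X(g\otimes1)\big)\in R\otimes R\otimes X
\]
by multiplying the first two factors in $R(\oLa)$. Apply \eqref{eq:mult} to this product. Elements of $R$ are supported on zero differentials, so only $\beta_2$ can be nonzero. Now expand the two inner maps $\kappa$ by \eqref{eq:kappa}, with summation indices $\beta_1$ for $f$ and $\beta_3$ for $g$. By naturality and coassociativity, all restrictions may be performed first.

Thus $\kappa(\kappa(f)\kappa(g))(H)$ is a sum with the same indices and denominators as \eqref{eq:mult}. Its numerator is obtained from $\xi$ by the following steps, followed by $\Ind_{H_2}$.
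\begin{enumerate}
\item Apply $c_{B_3,X}$, then $c^{-1}_{H_2B_2X,\,A_3}$, then $e_3$.
\item Apply $c_{B_1,\,H_2B_2X}$, then $c^{-1}_{A_2H_1H_2B_2X,\,A_1}$, then $e_1$.
\item Apply $c_{B_2,X}$, then $c^{-1}_{H_1H_2X,\,A_2}$, then $e_2$.
\end{enumerate}
Each contraction takes place at the far right, so it can be postponed to the end. All these braidings respect \eqref{eq:order}. Their composite is therefore the canonical isomorphism to the arrangement $H_1H_2X\,A_2B_2\,A_1B_1\,A_3B_3$.

By Lemma~\ref{lem:order}, this isomorphism is $\sigma$ followed by $c_{B_1,A_2B_2}$ and $c^{-1}_{A_2B_2,A_1}$. Since $e_2$ is a morphism to $\CC_{\gamma(\beta_2)}$, it turns these two braidings into the scalar
\[
v^{(\beta_1-\tau\beta_1,\,\gamma(\beta_2))}.
\]
This scalar is $1$, because $\tau$ fixes $\gamma(\beta_2)$. So the numerator is $\Gamma_{H_2,\boldsymbol\beta}(f,g)$, and $\kappa(\kappa(f)\kappa(g))=\kappa(fg)$.

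In general, let $x=fl$ and $y=gl'$ with $l,l'\in\bL$. Write $lg=\sum g_sl_s$ with $g_s\in R(\oLa)$ and $l_s\in\bL$. Since $\kappa$ is a map of bimodules,
\[
\kappa(xy)=\sum\kappa(fg_s)\,l_sl'=\sum\kappa\big(\kappa(f)\kappa(g_sl_sl')\big)=\kappa\big(\kappa(f)\,l\,\kappa(y)\big)=\kappa\big(\kappa(x)\kappa(y)\big).\qedhere
\]
\end{proof}

\subsection{An $\imath$Hall basis}

\begin{theorem}\label{thm:basis}
The map $\kappa$ induces a linear isomorphism
\[
\tH(Q,\Ib,\tau)\cong R\otimes\bL=\cH(\kk Q)\otimes\bL^+,
\]
under which the product becomes $x*y=\kappa(xy)$. In particular the elements $[M]\,E_N\,k$ form a basis of $\tH(Q,\Ib,\tau)$. Here $M$ and $N$ run over the isomorphism classes of representations of $Q$ and $Q_\bullet$, and $k\in\mathbf T$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:factor}, Proposition~\ref{prop:ideal} also holds in $\cD(\iLa)$. So the kernel of $\kappa$ on $\cD(\iLa)$ is a two-sided ideal. Since $\kappa$ is a right $\bL$-linear projection, this kernel is spanned by the elements $([M]-\kappa([M]))\,l$ with $l\in\bL^+$. It is therefore the ideal of Definition~\ref{def:iHall}.
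\end{proof}

\begin{proposition}\label{prop:LW}
Suppose that $\Ib=\emptyset$, that all $d_i=1$, and that there are no odd arrows. Then the $\imath$Hall algebra of $(Q,\tau)$ in \cite{LW23} is isomorphic to the subalgebra of $\tH(Q,\emptyset,\tau)$ spanned by the $[M]\,k$ with $M$ nilpotent. For acyclic $Q$ this is the whole algebra.
\end{proposition}

\begin{proof}
Let $M=(W,x,\eps)$ be a $\iLa$-module with cohomology $H(M)$, and let $\beta=\dimv\im\eps$. Up to normalization, $\kappa(1_M)$ counts the structures on $(W,\eps)$ that are isomorphic to $M$ and induce a given structure on the cohomology. The centralizer of $\eps$ acts transitively on the structures isomorphic to $M$, and it surjects onto the general linear group of the cohomology. Hence
\[
\kappa([M])=t\,[H(M)]\,\tk_{\tau\beta},
\]
where $t>0$ depends only on $\dimv M$ and $\beta$.

The algebra of \cite[\S3.2]{LW23} is obtained by identifying certain nilpotent modules with the same $H(M)$ and $\beta$, and inverting the classes of acyclic modules. It therefore maps to $\tH(Q,\emptyset,\tau)$. Its Hall basis \cite[\S3.3]{LW23} goes to nonzero multiples of the stated basis elements.
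\end{proof}

\section{$\imath$Hall algebras and $\imath$quantum groups}\label{sec:main}

In this section, we compare multiplication by a simple module with the action of $B_i$ on a parabolic Verma module. This yields the embedding of $\tUi$. We identify $\tH(Q,\Ib,\tau)$ with $R\otimes\bL$ and denote its product by $*$. Juxtaposition denotes the product in $R\rtimes\hL$.

\subsection{Multiplication by a simple module}

Fix $i\in\Iw$, and let $V_i\subseteq R$ be the $\hL$-submodule generated by $u_i$. It is finite-dimensional, and $u_i$ is killed by the black $E_j$. So $V_i$ is simple, and its highest weight is the restriction of $-\alpha_i$. Let $a_i$ be a lowest weight vector; it has degree $\wb\alpha_i$.

Let $\theta:A\to B$ be a $\tau$-isomorphism with $\dimv A=\alpha_i$. Restriction to a subspace of dimension vector $\alpha_{\tau i}$ gives a morphism $\res:R\to R\otimes\VV(B)$. For $a\in V_i$, define an operator $C_a$ on $R\otimes\hL$ by
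\[
C_a(r\otimes l)=|\GL_{\alpha_i}|^{-1}\,\lambda_\theta(a\otimes\res r\otimes l).
\]
Define also $\partial_i(rl)=r_i(r)K_i'\,l$ for $r\in R$ and $l\in\hL$. Here $r_i$ is the skew derivation of $\cH(\kk Q)$ given by Green's coproduct.

\begin{lemma}\label{lem:C}
\begin{enumerate}
\item $u_i*y=u_iy+C_{u_i}(y)$ for $y\in R\otimes\bL$.
\item $C_{E_j\cdot a}=[E_j,C_a]K_j^{-1}$ for $j\in\Ib$ and $a\in V_i$.
\item $C_{a_i}$ is a nonzero scalar times $K_{\wb\alpha_i}\,\partial_{\tau i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:mult} with $f=u_i$ and $g\in R$. Then $\beta_1=\beta_3=0$, and $W''$ equals either $H_1$ or $A_2$. These two cases give the two terms in (1).

The map $a\otimes y\mapsto C_a(y)$ is $\bL$-linear. So $E_jC_a=C_aE_j+C_{E_j\cdot a}K_j$, which is (2).

Since $a_i$ is killed by all black $F_j$, we have $c^{-1}(a_i\otimes z)=K_{\wb\alpha_i}z\otimes a_i$. The functional $e_\theta(a_i\otimes-)$ is supported in degree $\alpha_{\tau i}$, so it is a multiple of the coefficient of $u_{\tau i}$. This multiple is nonzero. Indeed $p_\theta(u_i,u_{\tau i})=1$, so $e_\theta$ is a nonzero invariant pairing of the simple modules $V_i$ and $V_{\tau i}$, and is therefore perfect. Now (3) follows from Proposition~\ref{prop:V}(4).
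\end{proof}

\subsection{The parabolic Verma module}

Put $R^c=R\cap\bU^-$. The subspace $\bU^-\subseteq\cH(\kk Q)$ is a right Hopf submodule over $\bU_\bullet^-$, so $\bU^-=R^c\otimes\bU_\bullet^-$. By \eqref{eq:comm}, the subalgebra $\bU^-\hL$ of $\tU$ is identified with $R^c\rtimes\hL$. The triangular decomposition shows that the left $\tU$-module
\[
\mathcal M=\tU\Big/\sum_{i\in\Iw}\tU E_i\hL
\]
is isomorphic to $R^c\otimes\hL$, with $\bU^-\hL$ acting by left multiplication.

Grade $\hL$ by giving $K_i$ degree $1$ and $K_i'$ degree $-1$ for $i\in\Iw$, and giving $\tU_\bullet$ degree $0$. Grade $\mathcal M$ through its factor $\hL$. For an operator $x$ on $\mathcal M$, write $x_0$ for its component of degree $0$. The algebras $\bU^-$ and $\bL$ act in degree $0$.

\begin{lemma}\label{lem:lead}
For $i\in\Iw$, the element $B_i$ acts on $\mathcal M$ with components of degrees $0$ and $2$ only. There is $z_i\in\CC^\times$ such that $(B_i)_0=F_i+z_i^{-1}C_{u_i}$.
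\end{lemma}

\begin{proof}
For $r\in R^c$ and $l\in\hL$, the element $E_{\tau i}$ sends $rl$ to $[E_{\tau i},r]\,l$. By \eqref{eq:comm}, it has components of degrees $1$ and $-1$, and the latter is $-(v_i-v_i^{-1})^{-1}\partial_{\tau i}$. So $Y=K_{\wb\alpha_i}E_{\tau i}$ acts in degrees $0$ and $2$. By Lemma~\ref{lem:C}(3), $Y_0$ is a nonzero scalar times $C_{a_i}$.

For $j\in\Ib$ put $\delta_j(x)=[E_j,x]K_j^{-1}$. This operation commutes with taking homogeneous components. With $j_1,\dots,j_m$ as in \eqref{eq:Ei}, let $Y'=\delta_{j_1}\cdots\delta_{j_m}(Y)$. By Lemma~\ref{lem:C}(2), $Y'_0$ is a nonzero scalar times $C_{u_i}$.

It remains to identify $Y'$. Suppose that $x\in\bU^+$ has weight $\xi$, and that $\nu+\xi$ is orthogonal to $\Ib$. Then
\[
\delta_j(K_\nu x)=v^{(\xi,\alpha_j)}K_\nu\,D_j(x)\,K_j^{-1}\ \in\ \CC^\times\cdot K_{\nu-\alpha_j}D_j(x).
\]
This applies to $Y$, because $\wb\alpha_i+\alpha_{\tau i}=\gamma(\alpha_{\tau i})$, and it continues to apply at each step. By \eqref{eq:Ei}, $Y'$ is a nonzero multiple of $\mathcal E_iK_i$.
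\end{proof}

\subsection{$\imath$Hall algebra realization of $\tUi$}

\begin{theorem}\label{thm:main}
For every Satake diagram of symmetrizable Kac-Moody type, there is an injective algebra homomorphism
\[
\Psi:\tUi\longrightarrow\tH(Q,\Ib,\tau)
\]
which is the identity on $\tU_\bullet$, with $\Psi(B_i)=u_i$ for $i\in\I$ and $\Psi(\tk_i)=z_i\tk_i$ for $i\in\Iw$. Its image is $\bU^-\otimes\bL^+\subseteq\cH(\kk Q)\otimes\bL^+$. In finite type, $\Psi$ is an isomorphism.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:lead}, the generators of $\tUi$ act on $\mathcal M$ in nonnegative degrees. So $x\mapsto x_0$ is a representation of $\tUi$ on $\mathcal M$. The operator $C_{u_i}$ sends $R\otimes\tU_\bullet\tk_\mu$ into $R\otimes\tU_\bullet\tk_{\mu+\alpha_i}$ for $\mu\in\Z\Iw$. Hence this representation preserves $R^c\otimes\bL$.

Let $\zeta$ be the linear automorphism of $R^c\otimes\bL$ which multiplies $R^c\otimes\tU_\bullet\tk_\mu$ by $\prod_iz_i^{\mu_i}$. For $i\in\Iw$ we have
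\[
\zeta\,(B_i)_0\,\zeta^{-1}=F_i+C_{u_i},\qquad \zeta\,\tk_i\,\zeta^{-1}=z_i\tk_i,
\]
and $\zeta$ commutes with $\tU_\bullet$. By Lemma~\ref{lem:C}(1), for each generator $x$ the operator $\zeta x_0\zeta^{-1}$ is left $*$-multiplication by the asserted image of $x$. Therefore $\Psi(x)=\zeta(x_0(1))$ defines an algebra homomorphism with the stated values and with image in $R^c\otimes\bL=\bU^-\otimes\bL^+$.

The operator $C_{u_i}$ lowers the white degree of the factor $R$ by $\alpha_{\tau i}$. So for a word $\mathbf j$ and $l\in\bL^+$,
\[
\Psi(B_{\mathbf j}\,l)=F_{\mathbf j}\,\zeta(l)+\text{terms of smaller white degree}.
\]
Let $\mathbf j$ run over $\mathcal J$ and $l$ over a basis of $\bL^+$. By triangularity, the elements $\Psi(B_{\mathbf j}l)$ form a basis of $\bU^-\otimes\bL^+$. The elements $B_{\mathbf j}l$ span $\tUi$ by Proposition~\ref{prop:PBW}. So $\Psi$ is injective with the stated image. In finite type $\bU^-=\cH(\kk Q)$ by Theorem~\ref{thm:RG}, and $\Psi$ is onto.
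\end{proof}

\subsection{Variations}

The elements $K_jK_j'$ $(j\in\Ib)$, $\tk_i$ $(i=\tau i\in\Iw)$ and $\tk_i\tk_{\tau i}$ $(i\ne\tau i\in\Iw)$ are central in $\tUi$ and in $\cD(\iLa)$. Setting them equal to nonzero scalars in $\tUi$ is the central reduction by which one recovers the $\imath$quantum groups with parameters \cite{LW22,WZ23}.

\begin{corollary}
The map $\Psi$ embeds each central reduction of $\tUi$ in the corresponding central reduction of $\tH(Q,\Ib,\tau)$. In finite type the two are isomorphic.
\end{corollary}

\begin{proof}
The image $\bU^-\otimes\bL^+$ is a direct summand of $\cH(\kk Q)\otimes\bL^+$ as a right $\CC[\mathbf T]$-module. So $\Psi$ remains injective after the reduction.
\end{proof}

\section{The reflection equation in a Hall algebra}\label{sec:AII}

In this section, we give a second realization in type AII. Here the black quantum group is produced by the Hall algebra itself.

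\subsection{The reflection equation algebra}

Put $t=v^{-1}$. For symbols $s_{ij}$ with $1\le i,j\le2n$, set
\[
Z_{ij,ab}=t^{\delta_{aj}}s_{ia}s_{jb}+(t-t^{-1})\,\delta_{a<j}\,s_{ij}s_{ab}.
\]
The reflection equation $RS_1R^{\mathsf T}S_2=S_2R^{\mathsf T}S_1R$ of \cite{No96,MRS03}, at the parameter $t$, reads
\begin{equation}\label{eq:RE}
t^{\delta_{ij}}Z_{ij,ab}+(t-t^{-1})\,\delta_{i<j}\,Z_{ji,ab}=t^{\delta_{ab}}Z_{ji,ba}+(t-t^{-1})\,\delta_{b<a}\,Z_{ji,ab}.
\end{equation}
Call $(i,j)$ \emph{allowed} if $j\le i$, or if $i$ is odd and $j=i+1$. Let $\mathcal S_n$ be the algebra defined by \eqref{eq:RE} and by $s_{ij}=0$ for all pairs that are not allowed.

By \cite[Lemma 2.1]{MRS03}, $\mathcal S_n$ is spanned by the lexicographically ordered monomials. By \cite[Theorem 2.8]{MRS03}, the coideal subalgebra $U_t^{\rm tw}(\mathfrak{sp}_{2n})\subseteq U_t(\mathfrak{gl}_{2n})$ is obtained from $\mathcal S_n$ as follows. For each odd $i$, one inverts $s_{i,i+1}$ and sets the central element $s_{i+1,i+1}s_{ii}-t^2s_{i+1,i}s_{i,i+1}$ equal to $t^3$.

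\subsection{Flags with a differential}

Let $\mathcal F_n$ be the category of finite-dimensional filtered $\kk$-spaces $0=V_0\subseteq V_1\subseteq\cdots\subseteq V_{2n}=V$ with an endomorphism $\eps$ such that
\[
\Ker\eps=\im\eps,\qquad \eps V_m\subseteq V_m\quad\text{for all even }m .
\]
A sequence is exact if it is exact on each $V_m$. The Hall algebra $\cH(\mathcal F_n)$ has the product
\[
(fg)(V)=\sum_Uv^{-\sum_{a<b}\mu_a\nu_b}f(V/U)\,g(U).
\]
Here $U$ runs over the $\eps$-stable subspaces on which $\eps$ is exact, with the induced filtration, and $\mu_a,\nu_b$ are the dimensions of the graded pieces of $V/U$ and $U$.

The \emph{level} of a one-dimensional subquotient of $V$ is the index at which its induced filtration jumps. The level of a nonzero vector is that of its span. A two-dimensional object is determined by the levels $i$ of $V/\Ker\eps$ and $j$ of $\Ker\eps$, and we call it $X_{ij}$. It lies in $\mathcal F_n$ exactly when $(i,j)$ is allowed.

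\begin{lemma}\label{lem:dec}
Every object of $\mathcal F_n$ is a direct sum of objects $X_{ij}$.
\end{lemma}

\begin{proof}
Suppose that $y\in V$, and that $\phi$ is a functional with $\phi(\eps y)=1$ and $\phi(y)=0$. Then $z\mapsto\phi(\eps z)\,y+\phi(z)\,\eps y$ is a projection onto $\kk y+\kk\eps y$ which commutes with $\eps$. By induction it suffices to choose $y$ and $\phi$ so that this projection preserves the filtration. Let $x\ne0$ have minimal level.

If $\eps x\ne0$, take $y=x$, and let $m$ be the level of $\eps x$. Either $x\in V_{m-1}$ or $V_{m-1}=0$. So we can choose $\phi$ to vanish on $V_{m-1}$.

If $\eps x=0$, take $y$ of minimal level $m$ with $\eps y=x$. Then $x\notin\eps V_{m-1}+\kk y$. So we can choose $\phi$ to vanish on $\eps V_{m-1}$.

In both cases the projection preserves the filtration.
\end{proof}

\begin{theorem}\label{thm:AII}
The assignment $s_{ij}\mapsto v^{-\delta_{i<j}}1_{X_{ij}}$ defines an algebra isomorphism $\mathcal S_n\cong\cH(\mathcal F_n)$.
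\end{theorem}

\begin{proof}
We verify \eqref{eq:RE} at a four-dimensional object $V$. Consider functions on the complete flags $L_1\subset L_2\subset L_3\subset V$, with the pairing $(f,g)=\sum_Lf(L)g(L)$. Let $T_r$ be the Hecke operator which sums over the flags that differ from a given one exactly in $L_{4-r}$. It is self-adjoint. Put $H_r=v^{-1}T_r$.

For a word $w=w_1w_2w_3w_4$, consider the flags whose successive quotients, from top to bottom, have levels $w_1,\dots,w_4$. Let $e_w$ be their characteristic function multiplied by $v^{-\#\{r<s\,:\,w_r<w_s\}}$. A count of lines in a plane shows that $H_r^{-1}$ acts on the positions $r$ and $r+1$ by
\begin{equation}\label{eq:Hecke}
e_{ab}\longmapsto t^{\delta_{ab}}e_{ba}+(t-t^{-1})\,\delta_{a>b}\,e_{ab}.
\end{equation}

Let $\pi$ be the characteristic function of the flags with $L_1=\eps L_2$ and $L_3=L_2+\Ker\eps$. Such a flag is determined by the subobject $L_2$. So the definition of the product gives $(s_{ia}s_{jb})(V)=(e_{iajb},\pi)$.

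Let $\rho$ be the characteristic function of the flags with $L_2=\Ker\eps$ and $L_1=\eps L_3$. Then $\pi=T_2\rho$. By \eqref{eq:Hecke},
\[
Z_{ij,ab}(V)=(H_2^{-1}e_{ijab},\pi)=v\,(e_{ijab},\rho).
\]
Both $T_1\rho$ and $T_3\rho$ are the characteristic function of the flags with $L_2=\Ker\eps$ and $L_1\ne\eps L_3$. Since $H_r^{-1}=H_r-v+v^{-1}$, it follows that $(H_1^{-1}e_{jiab},\rho)=(H_3^{-1}e_{jiab},\rho)$. By \eqref{eq:Hecke} this is \eqref{eq:RE}. So the map is a homomorphism.

The middle term of a nonsplit extension has a smaller endomorphism algebra than the direct sum of the end terms. By induction on $\dim V$ and $\dim\End V$, the Hall algebra is generated by the indecomposable objects. So the map is onto by Lemma~\ref{lem:dec}. By the same lemma and the Krull-Schmidt theorem, the number of isomorphism classes of dimension $2m$ equals the number of ordered monomials of degree $m$ in the allowed $s_{ij}$. These monomials span the degree $m$ part of $\mathcal S_n$, so the map is injective.
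\end{proof}

\begin{remark}
Lemma~\ref{lem:dec} is a case of the classification of square-zero operators on flagged spaces in \cite{BR12}. We included a proof to cover finite fields.
\end{remark}

\end{document}
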